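# A short proof that cr(Cₘ × Cₙ) = (m − 2)n for all n ≥ m ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glebsky and Salazar proved that the crossing number of $C_m\times C_n$ is $(m-2)n$ when $n$ is large compared with $m$. We give a short proof by counting dimensions. It works for all $n\ge m\ge3$, and so proves the conjecture of Harary, Kainen and Schwenk.

## 1. Introduction

In 1973 Harary, Kainen and Schwenk [9] conjectured the following statement.

**Theorem 1.** *If $n\ge m\ge 3$, then $\operatorname{cr}(C_m\times C_n)=(m-2)n$.*

**Previous results.** The statement was known for $m\le7$ [16, 4, 5, 15, 10, 2, 14, 1]. Glebsky and Salazar proved it for $n\ge \frac m2\big(\frac{(m+3)^2}{2}+1\big)$ in the preprint [7], and for $n\ge m(m+1)$ in the twenty-page journal version [8]. To my knowledge, that is the best previous exact result for general $m$. Salazar and Ugalde [17] proved the lower bound $(0.8-\varepsilon)mn$ for large $m$. Felsner, Knauer, Kogo and Miraftab [6] proved the conjectured bound for 1-planar drawings.

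**What is new.** We prove Theorem 1 in full, and hence the main theorems of [7] and [8], by a much shorter argument.

The proof in [7] uses robust drawings, a topological analysis of configurations of curves and arcs, six types of assigned crossings, and a long case analysis to exclude double counting. We replace this with one identity (Lemma 3) and a linear system having at most one equation per crossing. Only two outside facts are used:

- Two closed plane curves in general position cross an even number of times.
- A triangle-free graph on $n$ vertices has at most $n^2/4$ edges (Mantel [11]).

**Sources of ideas.** Deleting a heavily crossed cycle is the standard induction for this problem. The face $\Omega_t$ below comes from [7], as does the use of the cyclic order to assign crossings. Cutting at disjoint cycles comes from Adamsson and Richter [1]. The algebraic treatment of crossings follows Tutte [19]. Imposing one linear equation per crossing is inspired by OpenAI's proof of the Harary–Hill conjecture [12] (see [3]). The form $\sum x_iw_i^2$ in characteristic two, and the computation producing it, also occur in work of Schaefer and Štefankovič [18]. Its use is in the spirit of the anisotropy method of Papadakis and Petrotou [13].

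## 2. Conventions and a reduction

As usual, edges are drawn as simple polygonal arcs with no vertex in their interiors. The interiors meet in finitely many points, each a proper crossing of exactly two edges. A *face* of a drawn cycle is a component of its complement in the plane. Two cycles are *disjoint* if they have no common point in the drawing. The parity fact above has these immediate consequences.

**(P1)** Two cycles with no common vertex cross an even number of times. Two cycles with exactly one common vertex cross an odd number of times if and only if their edges alternate around that vertex.

**(P2)** A path with no vertex on a cycle $X$, and with both ends in the same face of $X$, crosses $X$ an even number of times.

The vertices of $C_m\times C_n$ are $v(i,t)$, with $i$ read modulo $m$ and $t$ modulo $n$. The *red* and *blue* edges are, respectively,
$$r(i,t)=v(i,t)\,v(i+1,t),\qquad b(i,t)=v(i,t)\,v(i,t+1).$$
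For fixed $t$, the edges $r(i,t)$ form the *red cycle* $R_t$, and the edges $b(i,t)$ form the *layer* $L_t$. For fixed $i$, the edges $b(i,t)$ form the *blue cycle* $B_i$. We let $t$ range over all integers, so $R_{t+n}=R_t$ and $L_{t+n}=L_t$.

For the upper bound, draw the blue cycles concentrically. Draw each red cycle as a radial path, closed by an edge that crosses the $m-2$ middle blue cycles. This gives $(m-2)n$ crossings.

The lower bound reduces to the following statement.

**Proposition 2.** *Let $n\ge m\ge3$. Suppose that in a drawing of $C_m\times C_n$ each red cycle takes part in fewer than $m$ crossings, and some three red cycles are pairwise disjoint. Then the drawing has at least $(m-2)n$ crossings.*

*Proof of Theorem 1 from Proposition 2.* Take a drawing with fewer than $(m-2)n$ crossings, where $n\ge m\ge3$ and $m+n$ is least possible. If $n\ge4$, deleting the edges of a red cycle leaves a subdivision of $C_m\times C_{n-1}$. Minimality therefore gives the following.

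- If $n>m$, at least $(m-2)(n-1)$ crossings remain. So each red cycle takes part in fewer than $m-2$ crossings.
- If $n=m$, at least $(m-3)m$ crossings remain (trivially so if $m=3$). So each red cycle takes part in fewer than $m$ crossings. By symmetry, so does each blue cycle.

Suppose that no three red cycles are pairwise disjoint. By Mantel's theorem and (P1), the number of crossings between distinct red cycles is at least
$$2\left(\binom n2-\frac{n^2}4\right)=\frac{n(n-2)}2 .$$
If $n>m$, some red cycle then takes part in at least $n-2>m-2$ crossings, which is impossible. If $n=m$, the supposition cannot hold for both colours, since that would give $n(n-2)$ crossings.

So Proposition 2 applies, after exchanging the colours if necessary when $n=m$. This is a contradiction. ∎

## 3. An identity

Let $K=\mathbb F_2(x_1,\dots,x_m)$ be the field of rational functions in $m$ variables over $\mathbb F_2$. Put $p_i=(1,x_i)\in K^2$, so that $\det(p_h,p_i)=x_h+x_i$. The space
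$$W=\Big\{w\in K^m:\ \sum_i w_ip_i=0\Big\}$$
has dimension $m-2$. Each $w\in W$ gives every edge a *weight* in $K^2$:
$$w(b(i,t))=w_ip_i,\qquad w(r(i,t))=S_i(w):=w_1p_1+\dots+w_ip_i\qquad(1\le i\le m).$$
Since $S_m(w)=0$, for every $i$ modulo $m$ we have
$$S_{i-1}(w)+S_i(w)=w_ip_i. \tag{1}$$
For an edge set $X$, let $wX$ be the function on edges that equals $w(e)$ for $e\in X$ and $0$ elsewhere.

We add edge sets modulo 2. For $k\le l<k+n$, define the *tube*
$$T(k,l)=R_k+L_k+\dots+L_{l-1}+R_l .$$
In particular, $T(k,k)=\emptyset$. For $k<l$, let $Q_i(k,l)$ be the cycle formed by $r(i,k)$, $r(i,l)$ and the edges of $B_i$ and $B_{i+1}$ in this tube. By (1),
$$wT(k,l)=\sum_{i=1}^m S_i(w)\,\mathbf 1_{Q_i(k,l)}. \tag{2}$$

Fix a drawing. Let $\chi(e,f)\in\mathbb F_2$ be the parity of the number of crossings of edges $e$ and $f$, with $\chi(e,e)=0$. For edge sets, put $\chi(X,Y)=\sum_{e\in X,f\in Y}\chi(e,f)$. For $K^2$-valued functions $\varphi,\psi$ on the edges, put
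$$\langle\varphi,\psi\rangle=\sum_{e,f}\chi(e,f)\det\big(\varphi(e),\psi(f)\big).$$
This pairing is bilinear. Also $\langle\varphi,\varphi\rangle=0$, because the terms $(e,f)$ and $(f,e)$ cancel.

**Lemma 3.** *Let $w,w'\in W$, and let $k\le j\le t$ with $t+1<k+n$.*

*(a) If $j<t$, then $\langle w'T(k,j),\,wT(t,t+1)\rangle=0$.*

*(b) Suppose that $k<j=t$, that $w\ne0$, and that $\chi(B_i,R_j)=0$ whenever $w_i\neq0$. Then*
$$\langle wT(k,j),\,wT(j,j+1)\rangle=\sum_i x_iw_i^2\ne0 .$$

*Proof.* (a) The two tubes have no common vertex, so this follows from (2) and (P1).

(b) Write $S_i=S_i(w)$, $X_i=Q_i(k,j)$ and $Y_i=Q_i(j,j+1)$. By (2), the pairing equals $\sum_{h,i}\det(S_h,S_i)\,\chi(X_h,Y_i)$. The determinant vanishes if $h=i$. If $h\not\equiv i,i\pm1 \pmod m$, then $X_h$ and $Y_i$ have no common vertex. So the pairing equals
$$\sum_i\det(S_{i-1},S_i)\,\big(\chi(X_{i-1},Y_i)+\chi(X_i,Y_{i-1})\big).$$

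In each of the pairs $(X_{i-1},Y_i)$, $(X_i,Y_{i-1})$ and $(B_i,R_j)$, the only common vertex is $v(i,j)$. These pairs realize the three ways of splitting the four edges at that vertex into two pairs. Exactly one of the splittings alternates, so (P1) gives
$$\chi(X_{i-1},Y_i)+\chi(X_i,Y_{i-1})=1+\chi(B_i,R_j).$$
The right side is $1$ whenever $w_i\ne0$. Moreover, $\det(S_{i-1},S_i)=w_i\sum_{h<i}w_h(x_h+x_i)$. Since $\sum_h w_h=0$, the pairing equals
$$\sum_{h<i}w_hw_i(x_h+x_i)=\sum_i x_iw_i\sum_{h\ne i}w_h=\sum_i x_iw_i^2 .$$

To see that this is nonzero, scale $w$ so that its entries are polynomials. Every monomial of $x_iw_i^2$ has odd degree in $x_i$ and even degree in all other variables. Hence different summands cannot cancel. ∎

## 4. One equation per crossing

Fix a drawing as in Proposition 2, and let $c$ be its number of crossings. We shall set up a periodic linear system with $(m-2)n$ unknowns and at most $c$ equations per period. Section 5 shows that it has no nonzero finitely supported solution, which forces $c\ge(m-2)n$.

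### Three sectors

Choose three pairwise disjoint red cycles, and call an integer $t$ *special* if $R_t$ is one of them. The intervals $[s,s')$ between consecutive special integers divide the residues modulo $n$ into three *sectors*. Let $\sigma(t)$ be the second largest special integer that is at most $t$. Then
$$\sigma(t)<t\quad\text{and}\quad t+1<\sigma(t)+n .$$

We need three definitions.

- The *past* $P_t$ is the union of the $R_k$ and $L_k$ with $\sigma(t)\le k<t$. Thus $k$ runs over the preceding sector and the earlier part of the sector of $t$.
- The layer $L_k$ and its edges are *opposite* the cycle $R_{\sigma(k)}$. Only the three chosen cycles have opposite edges. The edges opposite one of them are the blue edges in the sector between the other two. In particular, no edge of $P_t$ is opposite $R_t$.
- An index $i$ is *free at $t$* if every edge of $B_i$ that crosses $R_t$ is opposite $R_t$. For nonspecial $t$, this means that $B_i$ does not cross $R_t$.

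Because there are three sectors, two layers cannot each lie in the other's past. The same holds for two red cycles. This is what prevents double counting.

**Lemma 4.** *The following hold for all $t$ and $i$.*

*(a) Some red cycle is disjoint from $R_t$, and all such cycles lie in one face $\Omega_t$ of $R_t$.*

*(b) The edges of $B_i$ opposite $R_t$ cross $R_t$ an even number of times in total.*

*(c) If $i$ is free at $t$, then $v(i,k)\in\Omega_t$ for $\sigma(t)\le k<t$.*

*Proof.* (a) If $R_t$ met every other red cycle, it would take part in at least $2(n-1)\ge m$ crossings. If two red cycles lay in different faces of $R_t$, each of the $m$ paths $B_i-v(i,t)$ would cross $R_t$. Both contradict the hypothesis.

(b) If there are such edges, they form a path between the other two chosen cycles that avoids $v(i,t)$. Apply (a) and (P2).

(c) If $t$ is not special, the path $B_i-v(i,t)$ misses $R_t$ and meets a red cycle lying in $\Omega_t$. If $t$ is special, the blue path $v(i,\sigma(t)),\dots,v(i,k)$ misses $R_t$ and starts in $\Omega_t$. ∎

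### The equations

The unknown is a sequence $(F_t)_{t\in\mathbb Z}$ of vectors in $W$, which is **not** required to be periodic. Put $D_t=F_{t-1}+F_t$. The *conditions at $t$* are as follows.

**(E1)** $F_t(e)=0$ for every blue edge $e\in P_t$ that crosses an edge of $L_t$.

**(E2)** $(D_t)_i=0$ for every $i$ that is not free at $t$.

**(E3)** $D_t(e)=0$ for every red edge $e\in P_t$ that crosses $R_t$.

**(E4)** For every $i$ such that some edge of $B_i$ opposite $R_t$ crosses $R_t$,
$$(F_{t-1})_i=0\qquad\text{and}\qquad\sum_{k:\,\sigma(k)=t}\ \sum_{e\in R_t}\chi\big(e,b(i,k)\big)\det\big(F_k(e),p_i\big)=0 .$$

These conditions involve only the $F_k$ with $t-1\le k<t+n$.

**Lemma 5.** *The conditions at any $n$ consecutive integers are equivalent to at most $c$ homogeneous linear equations over $K$.*

*Proof.* We charge the equations to distinct crossings.

Each instance of (E1) is one scalar equation, since $e$ is blue. Charge it to a crossing of $e$ with $L_t$. No crossing is charged twice, because two layers cannot each lie in the other's past.

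Charge each instance of (E2) to a crossing of $R_t$ with an edge of $B_i$ that is not opposite $R_t$. Charge the two equations in an instance of (E4) to two crossings of $R_t$ with opposite edges of $B_i$. These exist by Lemma 4(b).

For (E3), fix $k$ with $\sigma(t)\le k<t$, and cut $R_k$ at those vertices $v(i,k)$ for which $i$ is free at $t$. By (1) and (E2), the weight $D_t(e)$ is constant on each piece. So each piece that crosses $R_t$ requires only two scalar equations.

By Lemma 4(c), each piece is either a path with both ends in $\Omega_t$ or the whole of $R_k$. Hence a piece that crosses $R_t$ does so at least twice, and we charge its equations to two of these crossings. Each pair of red cycles is considered at most once. ∎

## 5. Proof of Proposition 2

**Lemma 6.** *A finitely supported sequence $(F_t)$ that satisfies the conditions at every integer is zero.*

*Proof.* We first record two consequences of the conditions. By (E2) and (E3),
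$$D_t(e)=0\quad\text{for every edge }e\in P_t\text{ that crosses }R_t. \tag{3}$$
The second equation of (E4) holds trivially for those $i$ for which it was not imposed. Multiplying it by $w_i$ and summing over $i$ gives
$$\sum_{k:\,\sigma(k)=t}\langle F_kR_t,\,wL_k\rangle=0\qquad\text{for all }w\in W. \tag{4}$$

Suppose the sequence is nonzero. Let $j$ be least with $F_j\ne0$, and put $w=F_j=D_j$. Take consecutive special integers $s_0,\dots,s_3$ with
$$s_0<s_1\le j<s_2<s_3=s_0+n .$$
Then $\sigma=s_0$ on $[s_1,s_2)$ and $\sigma=s_1$ on $[s_2,s_3)$. Put
$$A_t=F_t\,T(\sigma(t),j)\quad(j\le t<s_3),\qquad A_{j-1}=A_{s_3}=0 .$$
We evaluate the following sum in two ways:
$$Z=\sum_{t=j}^{s_3-1}\langle A_t,\,wT(t,t+1)\rangle .$$

The terms with $t>j$ vanish by Lemma 3(a). If $w_i\ne0$, then $i$ is free at $j$ by (E2), so $\chi(B_i,R_j)=0$ by Lemma 4(b). Thus Lemma 3(b) applies to the term $t=j$, and $Z\ne0$.

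On the other hand, $T(t,t+1)=R_t+L_t+R_{t+1}$, so
$$Z=\sum_{t=j}^{s_3-1}\langle A_t,\,wL_t\rangle+\sum_{t=j}^{s_3}\langle A_{t-1}+A_t,\,wR_t\rangle . \tag{5}$$
We show that both sums vanish.

*The first sum.* Split $A_t$ into its blue part, $F_tR_{\sigma(t)}$, and $F_tR_j$.

- The blue part is supported in $P_t$, so it contributes $0$ by (E1).
- The terms $\langle F_tR_{\sigma(t)},wL_t\rangle$ add up to $0$ by (4) at $s_0$ and $s_1$, since $F_t=0$ for $t<j$.
- If $L_t$ is not opposite $R_j$, then $\langle F_tR_j,wL_t\rangle=0$. Indeed, by (E2), $w=D_j$ vanishes on the edges of $L_t$ that cross $R_j$. Opposite layers occur only if $j=s_1$, and then their terms add up to $0$ by (4) at $s_1$.

*The second sum.* Since $T(s_0,j)=T(s_0,s_1)+T(s_1,j)$, this sum equals
$$\sum_{t=j}^{s_3-1}\langle D_tT(\sigma(t),j),\,wR_t\rangle+\langle F_{s_2-1}T(s_0,s_1),\,wR_{s_2}\rangle+\langle F_{s_3-1}T(s_1,j),\,wR_{s_3}\rangle .$$

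- The tube $T(\sigma(t),j)$ lies in $P_t$, except for $R_j$ when $t=j$. So each term involving $D_t$ vanishes, by (3) and $\langle wR_j,wR_j\rangle=0$.
- In the last two terms, the blue edges of the tubes are opposite $R_{s_2}$ and $R_{s_3}$, respectively. They contribute $0$ by the first equation of (E4).
- The three chosen cycles are pairwise disjoint, so only $\langle F_{s_3-1}R_j,\,wR_{s_3}\rangle$ remains. But $R_{s_3}=R_{s_0}\subseteq P_j$. By (3), $w=D_j$ vanishes on every edge of this cycle that crosses $R_j$.

Hence (5) gives $Z=0$, a contradiction. ∎

*Proof of Proposition 2.* Let $N\ge1$. The sequences in $W$ supported on $0\le t<Nn$ form a space of dimension $N(m-2)n$. On this space the conditions at $t$ hold trivially unless $-n<t\le Nn$. By Lemma 5, all the conditions together therefore amount to at most $(N+1)c$ homogeneous linear equations. By Lemma 6, their only solution is zero. Thus
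$$(N+1)\,c\ \ge\ N(m-2)n .$$
Letting $N\to\infty$ gives $c\ge(m-2)n$. This proves Proposition 2, and with it Theorem 1. ∎
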